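# The Computational Complexity of General Equilibrium with Incomplete Markets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Walrasian equilibria exist by Kakutani's theorem, and computing one is PPAD-complete. When agents trade over time through a limited set of real assets, the general existence proofs use degree theory modulo 2 instead. We show that this reflects a real increase in complexity, unless PPA = PPAD. For economies with concave utilities, $S$ future states and $J$ independent real assets, we prove the following.

1. **PPA-completeness.** Computing an approximate equilibrium is PPA-complete. It is hard already with three states, two commodity futures and additively separable utilities.
2. **A parity dichotomy.** For all fixed $2\le J\le S$, the problem is PPA-complete if the number $S-J$ of missing markets is odd, and PPAD-complete if it is even.

## 1 Introduction

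Arrow and Debreu [AD54] proved that competitive prices exist when every good, at every date and in every contingency, is sold in a single market. Real economies offer far fewer contracts than contingencies. Radner [Rad72] therefore studied agents who trade a few assets today and visit spot markets tomorrow. He proved existence by a fixed point argument, at the cost of an exogenous bound on short sales.

Hart [Har75] showed that without this bound an equilibrium may fail to exist. The value of an asset depends on tomorrow's prices, so at some prices an asset becomes redundant and demand jumps. Ten years later Duffie and Shafer [DS85] proved that such failures are exceptional. They treated the span of the assets as an unknown in a Grassmannian and counted solutions modulo 2. Their argument was later recast as a fixed point theorem for subspaces, related to the Borsuk–Ulam theorem [HLM90, HMM90]. Path-following algorithms came next [BDE96].

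The first half of this story has a computational counterpart. Equilibria of complete markets are PPAD-hard for simple utilities [CDDT09, CPY17]. Papadimitriou, Vlatakis-Gkaragkounis and Zampetakis [PVZ23] formulated Kakutani's theorem as a PPAD-complete problem and used it to place Walrasian equilibrium with general concave utilities in PPAD. They proposed their method as a template for further equilibrium problems.

We know of no such classification for the second half. The basic question is whether Kakutani's theorem still suffices. That is, can equilibrium with incomplete markets be reduced to equilibrium with complete markets?

### 1.1 Our Contribution

1. **Complexity of equilibria in incomplete markets.** The answer is no, unless PPA = PPAD.

   **Informal Theorem 1** (Theorems 3.4 and 3.5). *Finding an approximate equilibrium with incomplete markets is PPA-complete. It remains hard with three states and two commodity futures.*

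   The class PPA [Pap94] contains PPAD, and the two are separated relative to an oracle [BCE+98]. Its natural complete problems include consensus halving and necklace splitting [FG18, FG19]. To our knowledge this is the first PPA-complete market equilibrium problem.

2. **The role of the number of missing markets.** We classify every fixed number of states and assets with $2\le J\le S$.

   **Informal Theorem 2** (Corollary 3.6). *The problem is PPA-complete if $S-J$ is odd and PPAD-complete if $S-J$ is even.*

   This parity is known to matter in topology. The index theorem for equilibria holds when $S-J$ is even and can fail otherwise [Mom03, Bic06, Mom12]. We show that the same parity determines the computational complexity.

**Organization.** Section 2 contains preliminaries. Section 3 defines the problem and states the results. Appendix A proves the inclusions and Appendix B proves hardness.

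### 1.2 Our Techniques

For the inclusions we search for prices together with a subspace that contains the asset returns, following [DS85]. We free one agent from the asset constraint, following [Cas06], and follow a piecewise-linear path, as in [ES76]. Describing the subspace by normal vectors modulo signs gives an undirected path. When $S-J$ is even, a different description is orientable and the path has a direction.

For hardness we use prices as the wires of a circuit, an idea from [CDDT09, CPY17]. The new ingredient is an agent with quadratic utility whose demand reveals one entry of the orthogonal projection onto the asset span. The circuit can thus read the span, however close the assets are to being redundant. It also sets the asset returns.

Near a point of redundancy the span is described by a line, and a vector and its negative give the same line. When $S-J$ is odd, complex multiplication turns this identification into the antipodal symmetry of Tucker's lemma. The connection between non-orientable spaces and PPA goes back to [Gri01, DEF+21].

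## 2 Preliminaries

**Notation.** We write $\mathbf 1$ for an all-ones vector, $\chi_s$ for a unit vector, and $\operatorname{clip}(t)=\max(-1,\min(1,t))$. The orthogonal projection onto a subspace $\mathcal A$ is $\Pi_{\mathcal A}$. The distance between two subspaces is the distance between their projections. For $\mathcal A\subseteq\mathbb R^S$ let
$$\iota(\mathcal A)=\Big\{\big(-\textstyle\sum_s t_s,\ t\big):t\in\mathcal A\Big\}\subseteq\mathbb R^{S+1}.$$
A *linear arithmetic circuit* uses rational constants, addition, multiplication by constants, $\min$ and $\max$.

PPA consists of the search problems reducible to the following one. Given a circuit describing a graph of maximum degree two, and a vertex of degree one, find another such vertex. PPAD is the directed version, in which in-degrees and out-degrees are at most one and the given vertex is a source.

We reduce from two known problems.

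**Theorem 2.1** ([ABB20]). *The following problem is PPA-complete. A circuit labels an $m\times m$ grid, with $m$ in binary, by elements of $\{1,i,-1,-i\}$. Antipodal boundary points have opposite labels. Find two points that are adjacent, possibly diagonally, and have opposite labels.*

**Theorem 2.2** ([FGH+21, Proposition 5.3]). *For some constant $c>0$ the following problem is PPAD-hard. Each variable $x_i\in[0,1]$ has one equation, either $x_i=1$ or $x_i=\max(0,\min(1,x_j-x_l))$. Satisfy all equations within $c$.*

## 3 Computational Complexity of Equilibria in Incomplete Markets

**Definition 3.1** (Economy). There are a present, called state $0$, and future states $1,\dots,S$. Each state has $L$ goods, and $n=L(S+1)$.

- Agent $h\in[H]$ has an endowment $e^h\in\mathbb R^n_{>0}$ and a concave nondecreasing utility $u_h:[0,X]^n\to\mathbb R$. The bound $X$ exceeds the total endowment of each good by at least $2$.
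- There are $J\le S$ assets. Asset $j$ delivers a bundle $a^j_s\in\mathbb R^L$ in state $s\ge1$.
- The assets are *independent*: for every $s$, the bundles $a^1_s,\dots,a^J_s$ are linearly independent.

The standard example is *commodity futures*, where asset $j$ delivers one unit of good $j$ in every future state. Independence holds for generic assets whenever $L\ge J$.

Spot prices $p=(p_0,\dots,p_S)$ determine the $S\times J$ return matrix $V(p)_{sj}=p_s\cdot a^j_s$. Let $V(p)_s$ be its row $s$, and let $q\in\mathbb R^J$ be the asset prices.

**Definition 3.2** (Budget). Agent $h$ can *afford* $x\in[0,X]^n$ with portfolio $\theta\in\mathbb R^J$ if
$$p_0\cdot(x_0-e^h_0)\le -q\cdot\theta,\qquad p_s\cdot(x_s-e^h_s)\le V(p)_s\,\theta\quad(s\ge1).$$

Portfolios are unbounded. Budgets do not change if we rescale $(p_0,q)$, or any one $p_s$, by a positive number.

**Definition 3.3** ($\varepsilon$-Equilibrium). An $\varepsilon$-equilibrium consists of nonzero spot prices $p_s\ge0$, asset prices $q$, and pairs $(x^h,\theta^h)$ such that:

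1. agent $h$ can afford $x^h$ with $\theta^h$;
2. no affordable bundle gives her utility above $u_h(x^h)+\varepsilon$;
3. $\|\sum_h(x^h-e^h)\|_\infty\le\varepsilon$ and $\sum_h\theta^h=0$.

### 3.1 The Computational Problem

> **IncompleteMarkets Problem.**
>
> **Input:** Rational endowments, assets and bound $X$; circuits computing the value and a supergradient of each $u_h$; a Lipschitz constant $\Lambda$ for the $\ell_1$ norm; and $\varepsilon>0$. All numbers are in binary.
>
> **Output:** An $\varepsilon$-equilibrium.

For general circuits, the stated properties of the utilities are a promise. Call a utility *simple* if it is a sum of one-variable functions, each with at most two linear or quadratic pieces. For simple utilities the promise can be checked in polynomial time.

**Theorem 3.4** (Inclusion). *An $\varepsilon$-equilibrium always exists, and IncompleteMarkets is in PPA. For fixed $S$ and $J$ with $S-J$ even, it is in PPAD.*

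**Theorem 3.5** (Hardness). *Fix $2\le J\le S$. IncompleteMarkets is PPAD-hard, and it is PPA-hard if $S-J$ is odd. Both statements hold for commodity futures and simple utilities.*

**Corollary 3.6.** *IncompleteMarkets is PPA-complete. For fixed $2\le J\le S$, it is PPA-complete if $S-J$ is odd and PPAD-complete if $S-J$ is even.*

In particular, the case $S=3$, $J=2$ has no polynomial-time reduction to the Kakutani problem of [PVZ23] unless PPA = PPAD.

**Remark 3.7.** One cannot change the parity by adding a state in which the assets deliver nothing, because that violates independence. The inclusions use independence only in Step 4 of Lemma A.2, to adjust prices. For arbitrary assets one can adjust the bundles $a^j_s$ there instead. This gives an $\varepsilon$-equilibrium of an economy whose assets are within $\varepsilon$ of the given ones.

## 4 Conclusions

Equilibrium with incomplete markets is complete for PPA, and the parity of the number of missing markets decides whether Kakutani's theorem suffices. Three questions remain open.

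- Our PPA-hardness uses exponentially small $\varepsilon$. Does it persist at inverse-polynomial accuracy, with all numbers polynomially bounded?
- Is the even case in PPAD when $S$ and $J$ are part of the input?
- What is the complexity for a single asset whose return can have either sign?

## A Omitted Proofs of Section 3: Inclusion of IncompleteMarkets

We use a small parameter $\xi=2^{-\mathrm{poly}}$, chosen last, and put $\gamma=\xi^2$. In this appendix $C$ denotes a bound of the form $2^{\mathrm{poly}(\text{input length})}$. It is independent of $\xi$ and may change from line to line.

Add $\alpha\,\mathbf 1\cdot x$ to every utility, where $\alpha=\varepsilon/(4nX)$, and add $\alpha$ to $\Lambda$. It suffices to find an $\varepsilon/2$-equilibrium of the new economy, in which all marginal utilities are at least $\alpha$. Rescale the assets so that $\|V(P)\|_F\le1/4$ for all $P$ in the unit simplex. Let $e_{\min}$ be the smallest entry of any endowment.

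### A.1 From Subspaces to Equilibria

Let $P\in\mathbb R^n_{>0}$, and let $\mathcal A\subseteq\mathbb R^S$ have dimension $J$. A *plan* for agent $h$ at $(P,\mathcal A)$ is a bundle $x\in[0,X]^n$ and a transfer vector $\tau$ with
$$P_s\cdot(x_s-e^h_s)\le\tau_s\qquad(s=0,\dots,S).\tag{1}$$
We require $\tau\in\iota(\mathcal A)$ for $h\ge2$, and only $\tau\in\iota(\mathbb R^S)$ for $h=1$. Thus agent 1 faces the single constraint $P\cdot x\le P\cdot e^1$. Since $\tau_s\ge-P_s\cdot e^h_s$ and $\sum_s\tau_s=0$, transfers are bounded by $C$ whenever $P\le2$.

**Lemma A.1** (Shrinking). *Let all entries of $P$ lie in $[\rho,2]$. If $(x,\tau)$ violates each inequality of (1) by at most $\sigma\le\rho e_{\min}$, then $(1-t)(x,\tau)$ is a plan for $t=\sigma/(\rho e_{\min})$. Moving $P$ and $\mathcal A$ by $\sigma$, with prices staying in $[\rho,2]$, changes each optimal utility by at most $C\sigma/\rho$.*

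*Proof.* We have
$$P_s\cdot((1-t)x_s-e^h_s)\le(1-t)\tau_s+\sigma-t\rho e_{\min}.$$
This proves the first claim, and the utility lost is at most $\Lambda nXt$. For the second claim, project the transfers of an optimal plan onto the new subspace. This violates the new inequalities by at most $C\sigma$, so we can shrink. ∎

Let $\Delta=\{P:\mathbf 1\cdot P=1,\ P\ge\xi\mathbf 1\}$, and let $P(y)$ be the Euclidean projection of $y\in\mathbb R^n$ onto $\Delta$. For rational $y$ and $\Pi_{\mathcal A}$, the ellipsoid method [GLS88] computes plans $(x^h,\tau^h)$ at $(P(y),\mathcal A)$ that are optimal within $\gamma$. Fix one deterministic implementation and define
$$z(y,\mathcal A)=y-P(y)-\sum_h(x^h-e^h).$$
Let $R=2+\lceil HX\rceil$. If $y_l=\pm R$, then $\pm z_l(y,\mathcal A)\ge1$.

**Lemma A.2.** *Suppose we are given rational pairs $(y^i,\mathcal A^i)$, all within $\gamma$ of $(y^0,\mathcal A^0)$, and convex weights $\mu_i$ with*
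$$\Big\|\sum_i\mu_i\,z(y^i,\mathcal A^i)\Big\|\le\gamma,\qquad\|(I-\Pi_{\mathcal A^0})V(P(y^0))\|\le\gamma.$$
*Then an $\varepsilon/2$-equilibrium can be computed in polynomial time.*

*Proof.* Write $P=P(y^0)$ and $\mathcal A=\mathcal A^0$.

*Step 1: averaging.* Average each agent's plans with the weights $\mu_i$. Project the transfers of agents $h\ge2$ onto $\iota(\mathcal A)$, and shrink. By concavity and Lemma A.1 we obtain plans $(x^h,\tau^h)$ at $(P,\mathcal A)$ that are optimal within $C\gamma/\xi=C\xi$. Their excess demand $Z=\sum_h(x^h-e^h)$ satisfies $\|y^0-P-Z\|\le C\xi$.

*Step 2: no good is over-demanded.* Summing (1) gives $P\cdot Z\le0$. Since $P$ is the projection of $y^0$, we have $(P'-P)\cdot(y^0-P)\le0$ for all $P'\in\Delta$. Hence $P'\cdot Z\le C\xi$. Taking the vertices of $\Delta$ gives $Z_l\le C\xi$ for every good $l$. In particular, all entries of all $x^h$ are at most $X-1$.

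*Step 3: markets clear.* An agent with slack $\sigma$ in (1) can buy $\min(\sigma,1)$ more units of a good and gain $\alpha\min(\sigma,1)$. So every slack is at most $C\xi$, and $P\cdot Z\ge-C\xi$.

Next, every price is at least $\rho=\alpha e_{\min}/(2\Lambda nX)$. Indeed, suppose $P_l<\rho$, and let $w=P\cdot e^1\ge e_{\min}$. Agent 1 can switch to $(1-P_l/w)x^1+\chi_l$ and gain at least $\alpha-\Lambda nXP_l/w\ge\alpha/2$. This is impossible for small $\xi$.

Together with Step 2, these bounds give $\|Z\|\le C\xi$. Since the slacks are small, also $\|\sum_h\tau^h\|\le C\xi$. Replace $\tau^1$ by $-\sum_{h\ge2}\tau^h\in\iota(\mathcal A)$. This violates (1) by at most $C\xi$.

*Step 4: making the assets span $\mathcal A$.* Let the columns of $B$ be a rational basis of $\mathcal A$, with $\|B\|\le1$. The matrix $W=\Pi_{\mathcal A}V(P)+tB$ has rank $J$ for all but at most $J$ values of $t$. Choose such a $t$ from $\{0,\gamma/J,\dots,\gamma\}$. Then $\|W-V(P)\|\le2\gamma$.

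By independence we can solve $V(p)=W$ with $\|p-P\|\le C\gamma$. All entries of $p$ are at least $\rho/2$. Put $q=W^{\top}\mathbf 1$. The transfers $(-q\cdot\theta,W\theta)$ then range exactly over $\iota(\mathcal A)$.

Let $\theta^h$ be the portfolio that produces $\tau^h$. Since $W$ is injective, $\sum_h\theta^h=0$. Shrink all pairs $(x^h,\theta^h)$ by a common factor $1-C\xi$ to make them affordable at $(p,q)$. Every affordable bundle belongs to a plan at $(p,\mathcal A)$, so Lemma A.1 shows that all agents are optimal within $C\xi$. Markets clear within $C\xi$. Take $\xi$ small enough. ∎

### A.2 Path Following

Let $Y$ be a $d$-dimensional polyhedral complex in which every $(d-1)$-cell lies in one or two $d$-cells. Those that lie in only one form the boundary. A *flag* is a chain of cells, one of each dimension. Equivalently, it is a $d$-simplex of the barycentric subdivision. We assume that cells have names of polynomial length and that adjacent flags are computable in polynomial time.

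Let a finite group $\Gamma$ act on $Y$, with every non-identity element moving each cell to a disjoint cell. Let it also act on $\mathbb R^d$ by changing signs of coordinates. We assume that the actions and canonical representatives of orbits are computable in polynomial time.

**Lemma A.3.** *Let $\lambda_0,\lambda_1$ be polynomial-time equivariant labelings of the cells of $Y$ by vectors in $\mathbb Q^d$. Assume the following.*

1. *For each boundary cell, the values of $\lambda_0$ and $\lambda_1$ on all its faces lie in one open half-space bounded by a hyperplane through $0$.*
2. *We are given the list of all orbits of flags whose $\lambda_0$-labels have $0$ in their convex hull. The list has odd length, and in each case $0$ is interior to the hull.*

*Then, for any $\sigma>0$ in binary, some flag has a convex combination of $\lambda_1$-labels of norm at most $\sigma$, and finding one is in PPA. It is in PPAD if $\Gamma$ is trivial, $Y$ has a polynomial-time orientation, and the local degrees of $\lambda_0$ on the listed flags sum to $\pm1$.*

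*Proof.* Take the barycentric subdivision of $Y\times[0,1]$. Its vertices are the cells $Q\times\{0\}$, $Q\times\{1\}$ and $Q\times[0,1]$. Label the first kind by $\lambda_0(Q)$ and the other two by $\lambda_1(Q)$.

We first put the labels in general position. Let $N=2\cdot d!$. At the canonical representative of an orbit of $c$-dimensional cells, add $t\,(N^{c},N^{2c},\dots,N^{dc})$ to the label, and extend equivariantly.

Any $d$ vertices of a simplex are cells of distinct dimensions. The determinant of their labels is a polynomial in $t$, whose coefficient of $t^d$ is a signed sum of $d!$ powers of $N$. By the rearrangement inequality one power exceeds each of the others by a factor at least $N$. So the polynomial is nonzero.

All coefficients have polynomial bit length. Hence a single $t=2^{-\mathrm{poly}}$ makes all these determinants nonzero, preserves assumptions 1 and 2, and moves each label by at most $\sigma$.

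Call a $d$-simplex *complete* if $0$ is in the convex hull of its labels. In a $(d+1)$-simplex, any convex weights that sum the labels to $0$ have at least $d+1$ positive entries. These weights therefore form either the empty set or a segment whose endpoints lie inside two different facets. So each $(d+1)$-simplex has zero or two complete facets.

Form a graph on the orbits of complete simplices, joining two if they have representatives in a common $(d+1)$-simplex. Degrees are at most two. By assumption 1, the vertices of degree one lie in $Y\times\{0\}$ or $Y\times\{1\}$. Those in $Y\times\{0\}$ are the listed ones, and we join all but one of them in pairs. Every other vertex of degree one is a solution. This proves the PPA claim.

Now let $Y$ be oriented and $\Gamma$ trivial. Order the vertices of a $(d+1)$-simplex positively, and let their labels be $\ell_0,\dots,\ell_{d+1}$. Let $D_i$ be the determinant with columns $(1,\ell_j)$ for $j\ne i$.

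By Cramer's rule, the segment of weights has direction $((-1)^iD_i)_i$. Hence $(-1)^iD_i$ has opposite signs at the two complete facets. A facet shared by two simplices receives opposite signs from them. Directing each edge from the positive facet to the negative one therefore directs the paths consistently.

The listed flags are sources or sinks according to their local degrees. Join them in pairs of opposite degree, and reverse all edges if the remaining one is a sink. ∎

### A.3 Inclusion to PPA

Let $k=S-J$ and
$$Y=\partial[-1,1]^{J+1}\times\dots\times\partial[-1,1]^{J+k}\times[-R,R]^n.$$
Subdivide $Y$ into cubes of side $\sigma$, where $1/\sigma$ is an integer. Write a point as $(\nu_1,\dots,\nu_k,y)$, and pad each $\nu_a$ with zeros to a vector of $\mathbb R^S$. The group $\Gamma=\{\pm1\}^k$ changes the signs of the $\nu_a$.

If the $\nu_a$ are linearly independent, let $\mathcal A(\nu)$ be their orthogonal complement. Otherwise let it be a fixed $J$-dimensional subspace. At the center of a cell, define $\lambda_1$ to have the coordinates
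$$\nu_a\cdot V(P(y))\chi_j\ \ (j\le J),\qquad\nu_a\cdot\nu_b\ \ (b<a),\qquad z(y,\mathcal A(\nu)).$$
There are exactly $\dim Y$ coordinates, and $\Gamma$ acts on them by signs.

To define $\lambda_0$, take a flag containing the point $(\chi_{J+1},\dots,\chi_{J+k},0)$, and let $(c_1,\dots,c_k,c_y)$ be the barycenter of its simplex. Put $s_a=\operatorname{sign}((\nu_a)_{J+a})$. The corresponding coordinates of $\lambda_0$ are
$$(\nu_a-s_ac_a)_j\ \ (j\le J),\qquad s_b\,(\nu_a-s_ac_a)_{J+b}\ \ (b<a),\qquad y-c_y.$$
They transform under $\Gamma$ in the same way.

Assumption 1 holds because, on a face $y_l=\pm R$, the corresponding coordinate of both labelings has sign $\pm$.

For assumption 2, suppose a flag has $0$ in the hull of its $\lambda_0$-labels. Then the first $J$ coordinates of $\nu_1$ are at most $2\sigma$ in absolute value on the flag. So $(\nu_1)_{J+1}=\pm1$ and $s_1$ is constant. By induction, the first $J+a-1$ coordinates of each $\nu_a$ are equally small and every $s_a$ is constant. After applying an element of $\Gamma$, all $s_a=1$. Then $\lambda_0$ is a translation in local coordinates, and the flag is the chosen one.

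Lemma A.3 now gives a flag with a convex combination of $\lambda_1$-labels of norm at most $\sigma$. The first two groups of coordinates are $C$-Lipschitz, so they are at most $C\sigma$ at every cell of the flag. Thus the $\nu_a$, which have length at least $1$, are almost orthogonal to each other and to the columns of $V(P(y))$. It follows that the subspaces $\mathcal A(\nu)$ on the flag are within $C\sigma$ of each other, and those columns are within $C\sigma$ of them. For $\sigma\le\gamma/C$, Lemma A.2 applies. This proves existence and inclusion in PPA. ∎

### A.4 Inclusion to PPAD

Fix $S$ and $J$ with $S-J$ even. Consider the compact manifold with boundary
$$M=\{(\mathcal A,W):\dim\mathcal A=J,\ W\in\mathbb R^{S\times J},\ \Pi_{\mathcal A}W=W,\ \|W\|_F\le1\}.$$
It has dimension $SJ$.

**Orientation.** Up to the order of the rows, a chart of $M$ consists of matrices $A\in\mathbb R^{(S-J)\times J}$ and $B\in\mathbb R^{J\times J}$. Here $\mathcal A$ is the graph of $A$, and $W$ has row blocks $B$ and $AB$. The Jacobian determinant of $(A,B)\mapsto(B,AB)$ is $\pm(\det B)^{S-J}$, with a fixed sign.

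Since $S-J$ is even, we can orient each chart so that the map $(\mathcal A,W)\mapsto W$ preserves orientation on the dense set $\det B\ne0$. These orientations agree on overlaps, so $M$ is oriented. A full-rank $W$ has exactly one preimage, so the map has degree $1$ over the open unit ball.

**Triangulation.** Representing $\mathcal A$ by $\Pi_{\mathcal A}$ makes $M$ a fixed compact semialgebraic set defined over $\mathbb Q$. Hence there are a finite simplicial complex $K$ and a semialgebraic homeomorphism $\varphi:|K|\to M$, defined over the real algebraic numbers [BCR98, §9.2]. We may take the vertices of $K$ rational.

The map $\varphi$ is Hölder continuous by Łojasiewicz's inequality [BCR98, §2.6]. It can be evaluated to $b$ bits in time $\mathrm{poly}(b)$ by bisection, since each comparison is a fixed quantifier-free formula. The complex $K$ inherits the orientation of $M$.

After a fixed subdivision of $K$, choose a rational map $g:|K|\to\mathbb R^{S\times J}$ that is affine on simplices and within $1/4$ of the $W$-component of $\varphi$. Choose it generically, so that its zeros are nondegenerate and interior to top simplices. Their local degrees sum to $1$. All these data are constants of the reduction.

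**Labels.** Let $Y$ be the product of the edgewise (Freudenthal) subdivision of $K$ and a cubical grid on $[-R,R]^n$, both exponentially fine. Let $\Gamma$ be trivial. At the center $(v,y)$ of a cell, compute a rational approximation $(\mathcal A,W)$ of $\varphi(v)$, and put
$$\lambda_1=\big(W-V(P(y)),\ z(y,\mathcal A)\big),\qquad\lambda_0=(g(v),y)-(t,t^2,\dots,t^d).$$
For a sufficiently small $t=2^{-\mathrm{poly}}$, the zeros of $\lambda_0$ lie in the interiors of simplices of the barycentric subdivision. There is a constant number of them, and linear algebra locates them. This gives assumption 2, with total degree $1$.

Assumption 1 holds on the faces $y_l=\pm R$ as before. On a cell over $\partial M$, let $W^*$ be the $W$-component of $\varphi$ at one point of the cell, so $\|W^*\|_F=1$. The first components of both labelings are within $1/2$ of $W^*$, and so have positive inner product with it.

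By Lemma A.3, finding a flag whose $\lambda_1$-labels have a convex combination of norm at most $\gamma/C$ is in PPAD. On such a flag $V(P(y))$ is close to $W$, whose columns are close to $\mathcal A$. If the mesh and the approximations are fine enough, Lemma A.2 applies. This completes the proof of Theorem 3.4. ∎

## B Omitted Proofs of Section 3: Hardness of IncompleteMarkets

Fix $2\le J\le S$. The assets are commodity futures, and we call good 1 *money*. In this appendix, constants in $O(\cdot)$ depend only on $S$.

### B.1 Networks

For a subspace $\mathcal A\subseteq\mathbb R^S$ containing $\mathbf 1$, let $\Theta$ be the orthogonal projection onto $\iota(\mathcal A)^\perp$. This complement is the orthogonal sum of the span of $\mathbf 1\in\mathbb R^{S+1}$ and $\{0\}\times\mathcal A^\perp$. Hence, for $0\le s\le S$ in the first formula and $1\le s,r\le S$ in the second,
$$\Theta_{s0}=\Theta_{0s}=\frac1{S+1},\qquad\Theta_{sr}=\frac1{S+1}+(I-\Pi_{\mathcal A})_{sr}.\tag{2}$$

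A *network* has a variable $y_{s,g}\in[-1,1]$ for each state $s$ and each $g\in\{2,\dots,L\}$. Each variable $y$, in state $s$, has one equation of one of two kinds.

- **Local:** $y=\operatorname{clip}(\ell)$, where $\ell$ is a rational affine form in the other variables of state $s$.
- **Link:** $y=\Theta_{sr}\,y'$, where $y'$ is a variable of some state $r$.

An *$\eta$-solution* consists of values for the variables and a matrix $V\in\mathbb R^{S\times J}$ such that:

- the first column of $V$ is $\mathbf 1$;
- $|V_{sj}-2-y_{s,j}|\le\eta$ for $j\ge2$;
- all equations hold within $\eta$, with $\mathcal A$ the column span of $V$.

Adding constant variables equalizes the number of variables across states. Adding a copy of a variable lets it refer to itself.

**Lemma B.1** (Simulation). *Given a network and $\eta>0$ in binary, one can construct in polynomial time an economy with commodity futures and simple utilities, and an $\varepsilon>0$, such that every $\varepsilon$-equilibrium yields an $\eta$-solution in polynomial time.*

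*Proof.* Let $\delta$ be a small constant times $\eta^2$. Replace each link by a new *sensor* variable $\hat y$, intended to equal $\delta\Theta_{sr}y'$, and the local equation $y=\operatorname{clip}(\hat y/\delta)$. Every variable gets its own good, whose price in units of money is intended to be $\pi=2+y$.

Below, $C$ denotes a bound $2^{\mathrm{poly}}$ in the size of the network and $\log(1/\delta)$, independent of $\varepsilon$. We choose $\varepsilon=2^{-\mathrm{poly}}$ last, so that $C\sqrt\varepsilon\le\delta$.

**The agents.** There are three kinds.

*Gate agents.* Each variable has one. Let its good be $g$, in state $s$. For a local variable let $\ell$ be its form and put $D=1$. For a sensor put $\ell=0$ and $D=1/\delta$. Substituting $y_l=\pi_l-2$ and $\pi_1=1$, write
$$2+\ell=\sum_{l\ne g}c_l\pi_l,$$
where $l$ ranges over the goods of state $s$. Let $A=1+4D\sum_l|c_l|$. The agent owns $A$ units of every good of state $s$ and $\varepsilon$ of every other good. Her utility is
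$$x_{s,g}+8\sum_{l\ne g}\min(x_{s,l},\,A-Dc_l).$$

*Link agents.* Each sensor has one. Let the sensor's good be $g$ in state $s$, and let its input be $y'$ in state $r$. The agent owns $10$ units of money in each state other than $r$. In state $r$ she owns $8$ units of money and one unit of the good of $y'$. She also owns $\varepsilon$ of every good. Her utility is
$$\kappa(2x_{s,g})+\sum_{s'\ne s}\kappa(x_{s',1}),\qquad\text{where }\kappa(0)=0,\quad\kappa'(c)=\max(1-c/20,\ 1/4).$$

*The bank.* Let $B$ bound the other agents' total endowment of any good, for all $\varepsilon\le1$. The bank owns $K=3n(B+1)+6$ units of every good, and we set $X=K+B+6$. Its utility is additively separable. The slope is $1$ for money. For every other good the slope is $3$ up to a *kink* and $1$ beyond it. The kink is at $K$ minus the constant defined in Step 4.

Now fix an $\varepsilon$-equilibrium.

**Step 1: prices.** The bank can keep its endowment, so its utility is at most $\varepsilon$ below that of its endowment. It holds at most $K+B+1$ of each good, and its slopes lie in $[1,3]$. Its total shortfall below $K$ is therefore at most $3n(B+1)+1$. So all its holdings lie in $[5,X-5]$.

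Let $g$ be the most expensive good of a state, and let $l$ be any good of that state. The bank can sell $p_l/p_g$ units of $g$ to buy one unit of $l$. This gains at least $1-3p_l/p_g$, so $p_l\ge p_g/4$.

We can thus normalize the price of money to $1$ in every state. Call the resulting prices $\pi$, and let $V=V(\pi)$, whose first column is $\mathbf 1$. Trading one unit of a good against money shows $1-\varepsilon\le\pi_g\le3+\varepsilon$. Put $y_g=\pi_g-2$; we clip these values at the end. Trading $\sqrt\varepsilon$ units gives two implications:
$$\begin{aligned}\text{the bank holds at least }\sqrt\varepsilon\text{ above the kink of }g&\ \Rightarrow\ y_g\le-1+\sqrt\varepsilon,\\ \text{the bank holds at least }\sqrt\varepsilon\text{ below the kink of }g&\ \Rightarrow\ y_g\ge1-\sqrt\varepsilon.\end{aligned}\tag{3}$$

**Step 2: transfers.** Let $\mathcal T=\{(-q\cdot\theta,V\theta):\theta\in\mathbb R^J\}$. The bank can add any $\tau\in\mathcal T$ with $\|\tau\|_\infty\le1$ to its money holdings. Since $\mathcal T$ is a subspace,
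$$|\mathbf 1\cdot\tau|\le\varepsilon\|\tau\|_\infty\qquad\text{for all }\tau\in\mathcal T.\tag{4}$$
This bound does not depend on how close $V$ is to being singular.

Let $\mathcal A$ be the column span of $V$. By (4), every $\tau\in\mathcal T$ is within $O(\varepsilon\|\tau\|)$ of $\iota(\mathcal A)$, and every $\tau\in\iota(\mathcal A)$ is within $O(\varepsilon\|\tau\|)$ of $\mathcal T$.

The transfers of any agent satisfy $\tau_s\ge-4LX$, so (4) gives $\|\tau\|_\infty\le8nX$. Summing her budget constraints yields
$$\pi\cdot x^h\le\pi\cdot e^h+C\varepsilon.\tag{5}$$

**Step 3: demands.** Without trading assets, a gate agent can afford the bundle
$$x^\circ_{s,l}=A-Dc_l\ \ (l\ne g),\qquad x^\circ_{s,g}=A+D(2+\ell)/\pi_g,$$
with zero in all other states. Its entries in state $s$ lie in $[1,2A]$, and it costs at least $\pi\cdot e^h-C\varepsilon$. We may assume $B\ge 2A$, so that it respects the bound $X$.

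The function $u_h(x)-\pi\cdot x/\pi_g$ does not depend on $x_{s,g}$. All price ratios lie in $[1/4,4]$. So in every other coordinate this function is maximized at $x^\circ$ and falls away from it with slope at least $1/4$.

By (5) and $\varepsilon$-optimality, her bundle is within $C\varepsilon$ of $x^\circ$ in those coordinates. It is then within $C\varepsilon$ in the coordinate $(s,g)$ as well, from above by (5) and from below by optimality.

A link agent holds at most $C\varepsilon$ of any good she does not value. Otherwise she could sell it and buy the good she values in that state, for which her marginal utility is at least $1/4$. By (5), her total spending is $O(1)$.

**Step 4: local equations.** Consider the good $g$ of a variable $y$. By Step 3, up to an error $C\varepsilon$, the net demands for it are as follows.

- Every other gate agent of that state demands the constant $-Dc_g$, with her own $D$ and $c_g$.
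- Every link agent whose input is $y$ demands $-1$.
- Its own gate agent demands $D(2+\ell)/\pi_g=D+D(\ell-y)/\pi_g$.
- If $y$ is a sensor, its own link agent demands some amount $x=5+(x-5)$.

The constant that defines the kink is the sum of the constant terms in this list. The remaining terms sum to
$$E=\frac{\ell-y}{\pi_g}\ \text{ for a local variable},\qquad E=-\frac{y}{\delta\pi_g}+x-5\ \text{ for a sensor}.$$
By market clearing, the bank's holding is within $C\varepsilon$ of the kink minus $E$. So (3) gives
$$E>2\sqrt\varepsilon\ \Rightarrow\ y\ge1-\sqrt\varepsilon,\qquad E<-2\sqrt\varepsilon\ \Rightarrow\ y\le-1+\sqrt\varepsilon.\tag{6}$$
For a local variable this says $y=\operatorname{clip}(\ell)+O(\sqrt\varepsilon)$.

**Step 5: links.** Let $y$ be a sensor in state $s$, with input $y'$ in state $r$. Since $0\le x\le O(1)$, a value of $y$ above a large constant times $\delta$ would make $E<-1$, contradicting (6). The same holds with signs reversed. Hence $y=O(\delta)$, and then (6) gives $|E|\le2\sqrt\varepsilon$.

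Let $c\in\mathbb R^{S+1}$ list the link agent's spending on the good she values in each state. Since $\pi_g=2+O(\delta)$, her utility is $\sum_{s'}\kappa(c_{s'})+O(\delta)$. Her income vector is within $C\varepsilon$ of $I=10\cdot\mathbf 1+y'\chi_r$. Put
$$c^*=10\cdot\mathbf 1+y'\,\Theta\chi_r.$$
Then $c^*-I\in\iota(\mathcal A)$, so by Step 2 she can afford to spend $c^*$ up to an error $C\varepsilon$. Therefore
$$\sum_{s'}\kappa(c_{s'})\ge\sum_{s'}\kappa(c^*_{s'})-O(\delta).$$

The entries of $c^*$ lie in $[8,12]$, so $\kappa$ is quadratic within distance $1$ of each of them. The vector
$$\nabla=(\kappa'(c^*_{s'}))_{s'}=\tfrac12\mathbf 1-\tfrac1{20}y'\Theta\chi_r$$
is nonnegative and orthogonal to $\iota(\mathcal A)$. Her budget constraints and Step 2 thus give $\nabla\cdot(c-c^*)\le C\varepsilon$. By concavity,
$$\sum_{s'}\kappa(c_{s'})\le\sum_{s'}\kappa(c^*_{s'})+C\varepsilon-\frac1{40}\sum_{s'}\min\{(c_{s'}-c^*_{s'})^2,1\}.$$

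Comparing the two bounds gives $c=c^*+O(\sqrt\delta)$. So $x=5+\Theta_{sr}y'/2+O(\sqrt\delta)$. Substituting in $|E|\le2\sqrt\varepsilon$ yields
$$y/\delta=\Theta_{sr}y'+O(\sqrt\delta).$$
Thus every original equation holds within $O(\sqrt\delta)\le\eta$, also after clipping the values to $[-1,1]$. Finally, $V_{sj}=\pi_{s,j}$ for commodity futures, so we have an $\eta$-solution. ∎

### B.2 PPAD-Hardness

Take an instance of Theorem 2.2 and put $y_i=2x_i-1$ in state $0$. Its equations become $y_i=\operatorname{clip}(1)$ and $y_i=\operatorname{clip}(y_j-y_l-1)$. Make all other variables constant, and apply Lemma B.1 with $\eta=c$. ∎

### B.3 PPA-Hardness

Let $S-J$ be odd, and take an instance of Theorem 2.1. Identify $\mathbb R^2$ with $\mathbb C$.

**An antipodal map.** Place the grid on $[-1,1]^2$, triangulate it, and interpolate the labels linearly. This gives an $O(m)$-Lipschitz map $T$ with $|T|\le1$ that is odd on the boundary. On a triangle without opposite labels we have $|T|\ge1/\sqrt2$. So any point with $|T|<1/\sqrt2$ solves the instance, and we may assume $|T(0)|\ge1/\sqrt2$.

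For $|z|=1$ define
$$G(z,r)=-\frac{T\big((1-r)z/\|z\|_\infty\big)}{T(0)}\quad(0\le r\le1),\qquad G(z,r)=-G(-z,-r)\quad(-1\le r\le0).$$
The two formulas agree at $r=0$. Also $G(z,\pm1)=\mp1$, and any point with $|G|\le1/2$ solves the instance.

For $\beta,\zeta\in[-1,1]^2$ put
$$\Phi(\beta,\zeta)=|\zeta|\,z\,G\big(z,\operatorname{clip}(4\operatorname{Re}(\bar z\beta))\big),\qquad\text{where }z^2=\zeta/|\zeta|,$$
and $\Phi(\beta,0)=0$. Replacing $z$ by $-z$ does not change the value. So $\Phi$ is well defined, $O(m)$-Lipschitz, and computable to any precision in polynomial time.

**Computing $\Phi$ by local equations.** We build a linear arithmetic circuit that approximates $\Phi$ within $0.005$, by the median argument of [FGHS23, Appendix E]. Extend $\Phi$ to $\mathbb R^4$ by clipping its arguments, and take a grid whose spacing $\sigma$ is a small constant times $1/m$. Shift the input by $i\sigma\mathbf 1/10$ for $i=0,\dots,8$.

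Each of the four coordinates is within $\sigma/30$ of a grid hyperplane for at most one $i$. For the other shifts, at least five in number, steep ramps extract the binary index of the grid cell exactly. A Boolean circuit, simulated by $\min$, $\max$ and $1-x$, then approximates $\Phi$ on that cell. The coordinatewise median of the nine results is accurate.

Scale all values of this circuit into $[-1,1]$. Since $\max(a,0)=\operatorname{clip}(a-1)+1$ for $|a|\le1$, the circuit becomes a system of local equations. For a small enough $\eta=2^{-\mathrm{poly}}$, errors of $\eta$ in these equations leave its output $\hat\Phi$ within $0.01$ of $\Phi$.

**The network.** Let $U\subseteq\mathbb R^S$ be spanned by $\mathbf 1,\chi_2,\dots,\chi_{J-1}$. Its complement has dimension $S-J+1$, which is even. Fix a real linear isometry
$$Q:\mathbb C\times\mathbb C^{(S-J-1)/2}\to U^\perp.$$
In the equations we use rational approximations of $Q$, accurate within $\eta$.

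For a vector $v=(z,w)$ in the domain of $Q$, and $\beta\in[-\tfrac12,\tfrac12]^2$, define
$$\zeta=z^2,\qquad f=\big(\beta+|z|^2-1,\ z\,w\big).$$
Here $zw$ is multiplication by the complex scalar $z$. Both $\zeta$ and $f$ are affine functions of $\beta$ and of the real matrix $vv^\top$.

The network does the following.

1. It links a constant $1$ in each state $r\ge1$ to each state $s\ge1$, and links the result to state $0$. By (2), it obtains $\Pi_{\mathcal A}$ at state $0$ within $O(\eta)$.
2. It computes $\hat\zeta$ and $\hat f$ from the formulas above, with $Q^\top\Pi_{\mathcal A}Q$ in place of $vv^\top$.
3. It computes $\hat\Phi$ from $(\beta,\hat\zeta)$, and imposes $2\beta_c=\operatorname{clip}(2\beta_c+2\hat\Phi_c)$ on both real coordinates $c$ of $\beta$.
4. Using links from state $0$ and a gain of $S+1$, it sets $y_{s,J}=(Q\hat f)_s/4$ for $s\ge1$.
5. For $2\le j<J$ and $s\ge1$, it sets $y_{s,j}=(\chi_j)_s$.

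Intermediate values are scaled by constants to fit in $[-1,1]$. Consider any $\eta$-solution.

**The span is described by a line.** The first $J-1$ columns of $V$ span a subspace within $O(\eta)$ of $U$. The last column adds at most one dimension. Hence
$$\Pi_{\mathcal A}=\Pi_U+Qvv^\top Q^\top+O(\eta),$$
where $v=(z,w)$ is either a unit vector or zero. Thus $\hat\zeta=\zeta+O(\eta)$ and $\hat f=f+O(\eta)$, and $|f|\le3$.

The last column of $V$ is $2\cdot\mathbf 1+Qf/4+O(\eta)$, and it lies in $\mathcal A$. Therefore, for some real $\mu=O(1)$,
$$\beta+|z|^2-1=\mu z+O(\eta),\qquad(z-\mu)\,w=O(\eta).\tag{7}$$

Note that $|\beta-1|\ge1/2$. If $v=0$, the first equation gives $\beta-1=O(\eta)$, a contradiction. So $v$ is a unit vector.

Suppose $|w|\ge\sqrt\eta$. The second equation gives $z=\mu+O(\sqrt\eta)$, so $\mu z=|z|^2+O(\sqrt\eta)$. The first equation then gives $\beta-1=O(\sqrt\eta)$, again a contradiction. Hence $|w|<\sqrt\eta$, and (7) becomes
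$$|z|=1-O(\eta),\qquad\beta=\mu z+O(\eta).$$

**Decoding.** Suppose $|\beta_c|\ge0.49$ for some coordinate $c$. Then $|\mu|\ge0.48$, so the clip in the definition of $\Phi$ equals $\operatorname{sign}\mu$. Hence
$$\Phi(\beta,\hat\zeta)=-\beta/|\beta|+O(m\eta).$$
So $\hat\Phi_c$ has the sign opposite to $\beta_c$ and magnitude above $0.6$. This violates the equation for $\beta_c$.

Therefore $|\beta_c|<0.49$ for both coordinates. The clips in item 3 are then inactive, so $\hat\Phi=O(\eta)$. It follows that $|\Phi(\beta,\hat\zeta)|\le0.02$, while $|\hat\zeta|\ge0.9$.

From $(\beta,\hat\zeta)$ we can thus compute a point with $|G|\le1/2$, and from it a triangle with opposite labels. Together with Lemma B.1, this reduces the problem of Theorem 2.1 to IncompleteMarkets, and completes the proof of Theorem 3.5. ∎
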